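\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{OP}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Cutoff for the nonlinear CDG process]{Cutoff for the nonlinear Chung--Diaconis--Graham process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quadratic polynomial over $\F_p$, and let $X_0=0$ and $X_n=f(X_{n-1})+b_n$, with independent steps $b_n$ uniform on $\{-8,\dots,8\}$. We show that for almost all $f$ this process has cutoff at time $\log_{17}p$, and we describe its stationary measure, which is not uniform.

More generally, for any degree $d\geq2$ and any finitely supported step distribution of entropy $H>4\log d$, almost every polynomial of degree $d$ gives cutoff at time $H^{-1}\log p$. The profile is Gaussian unless the steps are uniform on their support. The results are unconditional and hold for every large prime. They rest on an irreducibility theorem for the surface on which two trajectories collide.
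\end{abstract}

\maketitle

\section{Introduction}

Fix a finitely supported probability measure $\mu$ on $\Z$. Given a large prime $p$ and a map $f:\F_p\to\F_p$, consider the process
\begin{equation}\label{chain}
X_0=0,\qquad X_n=f(X_{n-1})+b_n,
\end{equation}
driven by independent samples $b_1,b_2,\dots$ from $\mu$. We write $\mu_n$ for the distribution of $X_n$, and we ask when $\mu_n$ comes close to a stationary measure.

For linear $f$ this is the process of Chung, Diaconis, and Graham \cite{CDG}. Eberhard and Varj\'u \cite{EV} proved that, for a fixed multiplier $a$ and almost all moduli, it mixes as soon as its entropy permits, provided that the entropy rate exceeds $\frac12\log a$. Breuillard and Varj\'u \cite{BV} proved a similar statement for most primes and most multipliers, assuming the Riemann hypothesis for Dedekind zeta functions. In the linear case $X_n$ is a sum of independent variables. For nonlinear $f$ it is not, and the literature contains the following results.
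\begin{itemize}
\item For the lazy simple random walk, all but a vanishing proportion of the $p!$ bijections $f$ give mixing time $O(\log p)$ (Chatterjee--Diaconis \cite{CD}, who asked for concrete examples).
\item For inversion, $f(x)=1/x$, the mixing time has order $\log p$ (He--Pham--Xu \cite{HPX}). The proof uses expansion in $\mathrm{SL}_2(\F_p)$.
\item For nonlinear rational bijections of bounded degree, and for $x\mapsto x^2\pm1$ when $p\equiv3\pmod4$, a lazy version of the chain mixes in at most $p^{1+o(1)}$ steps (He \cite{He}; see also Shkredov \cite{Shk}).
\end{itemize}
When $f$ is not a bijection, the stationary measure is itself unknown in general, and so is its uniqueness. Diaconis, He, and Isaacs \cite{DHI} drew attention to this for the ``square-and-add'' chain.

We determine the mixing time, and the shape of the transition, for almost all polynomials of a given degree $d\geq2$, under a lower bound on the entropy of the steps. Put
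\[
I_n=\sum_{i=1}^n\log\mu(b_i)^{-1}.
\]
Let $H$ and $V$ be the mean and variance of $I_1$, so that $H$ is the entropy of $\mu$. Let $\Phi$ be the standard normal distribution function, and let $\|\cdot\|$ be the $l^1$ norm.

\begin{theorem}\label{main}
Let $d\geq2$ and assume $H>4\log d$. Let $T=T(p)\to\infty$. For a proportion $1-o(1)$ of the polynomials $f\in\F_p[x]$ of degree $d$, the chain \eqref{chain} has a unique stationary measure $\pi$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $V>0$ then, uniformly in $n\geq1$,
\[
\frac12\|\mu_n-\pi\|=\Phi\left(\frac{\log p-Hn}{\sqrt{Vn}}\right)+o(1).
\]
\item If $V=0$ then $\frac12\|\mu_n-\pi\|$ is $1-o(1)$ for $Hn\leq\log p-T$, and $o(1)$ for $Hn\geq\log p+T$.
\end{enumerate}
\end{theorem}

Bordenave, Caputo, and Salez found cutoff at the entropic time, and a Gaussian profile, for walks on random directed graphs \cite{BCS1,BCS2}. Such a graph takes about $p\log p$ random bits to specify, whereas our $f$ takes $O(\log p)$.

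For uniform steps on $L$ points the hypothesis reads $L>d^4$. For any $\mu$ other than a point mass it is satisfied by a suitable convolution power $\mu^{*r}$. So the theorem also applies to any such random walk that is interrupted by $f$ after every $r$th step.

It is not necessary to randomize all of $f$. We may fix an arbitrary polynomial and randomize only the starting point and the location and scale of the steps:
\begin{equation}\label{family}
X_0=x,\qquad X_n=f(X_{n-1})+\gamma+\lambda b_n.
\end{equation}

\begin{theorem}\label{everyf}
Let $d\geq2$ and assume $H>4\log d$. There are $c,C>0$ such that the following holds for every large prime $p$ and every $f\in\F_p[x]$ of degree $d$. Choose $x,\gamma\in\F_p$ and $\lambda\in\F_p^\times$ uniformly and independently. Let $P$ be the transition matrix of \eqref{family}, let $\pi$ be a stationary measure of $P$, and put $\Delta_n=\frac12\|\delta_xP^n-\pi\|$.
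\begin{enumerate}[label=(\roman*)]
\item Outside a proportion $O(p^{-c})$ of the pairs $(\gamma,\lambda)$, the stationary measure is unique and
\[
\max_{y\in\F_p}\|\delta_yP^n-\pi\|\ll p^{-c}\qquad(n\geq C\log p).
\]
\item For each $n\geq1$ and $T\geq0$ we have
\[
\P(I_n\leq\log p-T)-\mathcal R\leq\Delta_n\leq\P(I_n<\log p+T)+\mathcal R,
\]
where $\mathcal R=\mathcal R(x,\gamma,\lambda)\geq0$ has mean $O(e^{-cT}+p^{-c})$.
\end{enumerate}
\end{theorem}

There are three steps in the proof.
\begin{enumerate}
\item Two step sequences lead to the same endpoint when $(x,\gamma,\lambda)$ lies on a certain surface, whose degree is exponential in $n$. We prove that this surface is absolutely irreducible, apart from the plane $\lambda=0$, whenever $n\geq3$ and the sequences differ in both their first and last steps. This is the main new ingredient.
\item By the Lang--Weil estimate, two such sequences define nearly orthogonal operators on average over $(\gamma,\lambda)$, as long as $d^n$ is much smaller than $p^{1/4}$. The hypothesis $H>4\log d$ says that the entropic time lies in this range.
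\item Pairs with a common beginning or end have positive probability, and the common part cannot be cancelled because $f$ need not be injective. We strip it off one step at a time by an operator inequality.
\end{enumerate}
The plan of averaging a collision probability over a parameter, and evaluating it through irreducibility, is that of Breuillard and Varj\'u \cite{BV}. Discarding atypical step sequences before taking an $l^2$ norm follows \cite{BV,EV}. For the iterates of a single quadratic polynomial, collisions were counted by Weil's theorem in work of Bach \cite{Bach} and Heath-Brown \cite{HB}.

In the quadratic case we can also say what $\pi$ looks like. Grow a random rooted tree as follows. Independently for each vertex and each $a\in\supp\mu$, with probability $1/2$ give the vertex two children along edges labelled $a$. The weight of a vertex is the product of $\mu(a)$ over the labels $a$ between it and the root. The total weight $W_j$ at depth $j$ is a nonnegative martingale. Let $W$ be its limit.

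\begin{theorem}\label{stationary}
Assume $H>4\log2$. For a proportion $1-o(1)$ of the quadratic polynomials $f$, the distribution of $p\,\pi(y)$, for uniform $y\in\F_p$, is within $o(1)$ of that of $W$ in the L\'evy metric. Moreover
\[
|\supp\pi|=(1-\alpha+o(1))p,
\]
where $\alpha$ is the solution in $(0,1)$ of $\alpha=((1+\alpha^2)/2)^{|\supp\mu|}$.
\end{theorem}

A martingale of this kind describes the stationary measure of a random directed graph \cite{BCS1}. A branching heuristic due to Cowan led He \cite{He} to conjecture a formula for the size of the support for $x\mapsto x^2\pm1$. That particular chain is outside our range: we do not know how to remove the hypothesis on $H$, or how to treat a specified polynomial.

\subsection{Notation}

Constants, including those implied by $O$ and $\ll$, depend only on $d$ and $\mu$, and $o(1)$ refers to $p\to\infty$. We assume that $p>d$ and that $\supp\mu$ injects into $\F_p$. In Sections \ref{sc:count}--\ref{sc:stationary}, $\E$ is the average over $x,\gamma,\lambda$, while $\P$ refers to the steps or to the random tree.

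Measures on $\F_p$ are row vectors, and $u$ is the uniform probability measure. For vectors and matrices alike, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ are the Euclidean norm and inner product of the entries. Finite sequences are called words, and $\mu(b)=\prod_i\mu(b_i)$ for a word $b$. The group of $N$th roots of unity is $\Omega_N$.

\subsection{Organization of the paper}

Sections \ref{sc:irred}, \ref{sc:count}, and \ref{sc:peel} carry out the three steps above. Theorems \ref{main} and \ref{everyf} are deduced in Section \ref{sc:bounds}, and Theorem \ref{stationary} in Section \ref{sc:stationary}. Section \ref{sc:OP} lists what remains open.

\section{Irreducibility via charts at infinity}\label{sc:irred}

Let $k$ be an algebraically closed field whose characteristic does not divide $d$, and let $f\in k[x]$ have degree $d\geq2$. A word $b\in k^n$ determines elements of $R=k[x,\gamma,\lambda]$ by
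\begin{equation}\label{orbit}
x_1=x+\lambda b_1,\qquad x_{i+1}=f(x_i)+\gamma+\lambda b_{i+1}.
\end{equation}
A second word $b'\in k^n$ determines $x_1',\dots,x_n'$ in the same way. Put $F_i=x_i-x_i'$ and $F=F_n$. Then $\lambda$ divides $F$, and $F_i$ divides $F_{i+1}$ whenever $b_{i+1}=b'_{i+1}$.

\begin{proposition}\label{irred}
Suppose $b_1\neq b_1'$, and let $t$ be the length of the longest common suffix of $b$ and $b'$. Then $F/\lambda$ is not divisible by $\lambda$, and it has at most $(d-1)(t+1)$ irreducible factors. If $t=0$ and $n\geq3$, then $F/\lambda$ is irreducible.
\end{proposition}

The idea is to follow each factor of $F$ through a sequence of regions at infinity. In the $j$th region, $x_j$ and $x_j'$ are free coordinates of size $|\gamma|^{1/d}$. In the last one, $F$ is visibly irreducible.

The case $n=1$ is trivial, so let $n\geq2$. After multiplying all variables by a common constant we may assume that $f$ is monic. Since $\lambda=(x_1-x_1')/(b_1-b_1')$, we have $R=k[x_1,x_1',\gamma]$.

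Let $A=k[z,z'][[\tau]]$. For $1\leq j\leq n-1$, a \emph{chart of level $j$} is a $k$-algebra homomorphism $\phi:R\to A[\tau^{-1}]$ such that
\[
\phi(x_j)=z/\tau,\qquad\phi(x_j')=z'/\tau,\qquad\phi(\gamma)=-\tau^{-d},\qquad\ell_\phi:=\tau\phi(\lambda)\in A.
\]
There is a unique chart $\phi_1$ of level $1$, and $\ell_{\phi_1}=(z-z')/(b_1-b_1')$.

If $\phi(G)\neq0$, write $\phi(G)=\tau^eG_\phi$ with $G_\phi\in A\setminus\tau A$, and let $[G]_\phi\in k[z,z']$ be the reduction of $G_\phi$ modulo $\tau$. Both $G_\phi$ and $[G]_\phi$ are multiplicative in $G$. In a chart of level $j$, induction on $i\geq1$ gives
\[
\phi(x_{j+i})\in\tau^{-d^i}\big((z^d-1)^{d^{i-1}}+\tau A\big),
\]
and likewise for $x'_{j+i}$. Hence, with $N=d^{n-j-1}$,
\begin{equation}\label{leading}
[F]_\phi=(z^d-1)^N-(z'^d-1)^N=\prod_{\zeta\in\Omega_d}(z-\zeta z')\prod_{\omega\in\Omega_N\setminus\{1\}}C_\omega,
\end{equation}
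where
\[
C_\omega=(z^d-1)-\omega(z'^d-1).
\]
For $\omega\neq1$ the projective closure of $C_\omega=0$ is smooth, so $C_\omega$ is irreducible. Thus, for each divisor $G$ of $F$, the polynomial $[G]_\phi$ is a constant times a subproduct of \eqref{leading}.

Let $S_\phi(G)$ be the set of $\zeta$ such that $z-\zeta z'$ divides the homogeneous part of $[G]_\phi$ of highest degree. For $F$ this part is $z^{dN}-z'^{dN}$, which is squarefree. So any factorization of $F$ gives a partition of $\Omega_{dN}$ into the sets $S_\phi(G)$. The factor $C_\omega$ contributes the $d$ solutions of $\zeta^d=\omega$.

Next we pass from one level to the next. Let $\phi$ have level $j\leq n-2$, and choose $\rho,\rho'\in\Omega_d$. The elements
\[
Y=\tau^d\phi(x_{j+1}),\qquad Y'=\tau^d\phi(x'_{j+1})
\]
of $A$ reduce modulo $\tau$ to $y=z^d-1$ and $y'=z'^d-1$. These are local coordinates at $(\rho,\rho')$, so
\[
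A\subset k[[z-\rho,z'-\rho',\tau]]=k[[Y,Y',\tau]].
\]
Let $\psi:k[[Y,Y',\tau]]\to A$ be the substitution
\[
Y\mapsto\tau^{d-1}z,\qquad Y'\mapsto\tau^{d-1}z',\qquad\tau\mapsto\tau.
\]
Its image lies in $A$ because $d\geq2$. Then $\phi'=\psi\circ\phi$ is a chart of level $j+1$, which we call the \emph{child} of $\phi$ at $(\rho,\rho')$. Note that
\begin{equation}\label{ell}
\ell_{\phi'}\equiv\ell_\phi(\rho,\rho',0)\pmod\tau.
\end{equation}

\begin{lemma}\label{child}
Let $G$ divide $F$, and let $\zeta\in\Omega_{dN}$. If $\zeta^d\neq1$, or if $\zeta=\rho/\rho'$, then
\[
\zeta\in S_\phi(G)\iff\zeta^d\in S_{\phi'}(G).
\]
\end{lemma}

\begin{proof}
Expand
\[
G_\phi=\sum g_{i,i',l}\,Y^iY'^{i'}\tau^l.
\]
Let $r(G)$ be the least value of $i+i'$ with $g_{i,i',0}\neq0$. This is the order of vanishing of $[G]_\phi$ at $(\rho,\rho')$. Let $w$ be the least value of $(d-1)(i+i')+l$ with $g_{i,i',l}\neq0$. Then $w\leq(d-1)r(G)$ and
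\[
[G]_{\phi'}=\sum_{(d-1)(i+i')+l=w}g_{i,i',l}\,z^iz'^{i'}.
\]
Therefore $\deg[G]_{\phi'}\leq r(G)$. If equality holds, then $w=(d-1)r(G)$, and the highest part of $[G]_{\phi'}$ is
\begin{equation}\label{cone}
\sum_{i+i'=r(G)}g_{i,i',0}\,z^iz'^{i'}.
\end{equation}
Both $\deg[G]_{\phi'}$ and $r(G)$ are additive over products, and for $G=F$ both equal $N$, by \eqref{leading}. Applying the inequality to $G$ and to $F/G$, we see that equality holds for every divisor $G$.

Up to renaming the variables, \eqref{cone} is the lowest homogeneous part of $[G]_\phi$ in the coordinates $y,y'$. In these coordinates $C_\omega=y-\omega y'$. The linear factors in \eqref{leading} are units at $(\rho,\rho')$, except for $z-(\rho/\rho')z'$, which is a unit times $y-y'$. Hence an element $\omega\neq1$ lies in $S_{\phi'}(G)$ exactly when $C_\omega$ divides $[G]_\phi$, and $1$ lies in $S_{\phi'}(G)$ exactly when $z-(\rho/\rho')z'$ divides $[G]_\phi$. This is the claim.
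\end{proof}

\begin{proof}[Proof of Proposition \ref{irred}]
Write $S=S_{\phi_1}$. Give $x_1,x_1',\gamma$ the weights $1,1,d$. Then $[G]_{\phi_1}$ is the part of $G$ of highest weight, evaluated at $(z,z',-1)$. If $S(G)$ is empty, that part is a constant times a power of $\gamma$. But the highest part of $F$ is
\[
(x_1^d+\gamma)^{d^{n-2}}-(x_1'^d+\gamma)^{d^{n-2}},
\]
which is not divisible by $\gamma$. So $S(G)$ is nonempty for every nonconstant divisor $G$ of $F$. It follows that $F$ is squarefree. Since $S(\lambda)=\{1\}$, the irreducible factors of $F/\lambda$ partition $\Omega_{d^{n-1}}\setminus\{1\}$ into nonempty sets.

Define the \emph{type} of $\zeta\in\Omega_{d^{n-1}}\setminus\{1\}$ to be $(r,\xi)$, where $r$ is minimal with $\zeta^{d^r}=1$, and $\xi=\zeta^{d^{r-1}}$. Here $1\leq r\leq n-1$ and $\xi\in\Omega_d\setminus\{1\}$. For any sequence of successive children $\phi_1,\dots,\phi_r$, Lemma \ref{child} gives
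\begin{equation}\label{type}
\zeta\in S(G)\iff\xi\in S_{\phi_r}(G).
\end{equation}
Thus membership of $S(G)$ depends only on the type. In particular, $F/\lambda$ has at most $(d-1)(n-1)$ irreducible factors.

Now suppose $t=0$ and $n\geq3$. Let $G$ be an irreducible factor of $F/\lambda$, take $\zeta\in S(G)$, and put $\zeta_j=\zeta^{d^{j-1}}$. For $1\leq j\leq n-2$, let $\phi_{j+1}$ be the child of $\phi_j$ at $(\zeta_j,1)$ if $\zeta_j^d=1$, and at any point with $\rho\neq\rho'$ otherwise. Put $\phi=\phi_{n-1}$. By Lemma \ref{child}, $\zeta_{n-1}\in S_\phi(G)$. Since $\zeta\neq1$, the first child is taken at a point with $\rho\neq\rho'$. So \eqref{ell} shows that $\ell_\phi$ is congruent modulo $\tau$ to a nonzero constant $\kappa$.

We have
\[
F_\phi=\tau^df(z/\tau)-\tau^df(z'/\tau)+(b_n-b_n')\tau^{d-1}\ell_\phi.
\]
Regard this as an element of $k[[z,z',\tau]]$, and give $z,z',\tau$ the weights $d-1,d-1,d$. Its part of lowest weight is
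\[
z^d-z'^d+(b_n-b_n')\kappa\tau^{d-1}.
\]
This polynomial is irreducible, by Eisenstein's criterion at the prime $z-z'$. Hence one of $G_\phi$ and $(F/G)_\phi$ is a unit in $k[[z,z',\tau]]$. The first is not, since $[G]_\phi$ is divisible by $z-\zeta_{n-1}z'$. So $[F/G]_\phi$ is a divisor of $z^d-z'^d$ that does not vanish at the origin, and therefore $S_\phi(G)=\Omega_d$.

By \eqref{type}, $S(G)$ contains every element whose type has $r=n-1$. This is true of each irreducible factor $G$ of $F/\lambda$, and the sets $S(G)$ are disjoint. So there is only one factor.

Finally let $t$ be arbitrary. If $n-t\leq2$, the bound $(d-1)(n-1)$ suffices. Otherwise $F_{n-t}/\lambda$ is an irreducible factor of $F/\lambda$, by the case just proved. Since $S(F_{n-t})=\Omega_{d^{n-t-1}}$, it accounts for all types with $r<n-t$. Only $(d-1)t$ types remain, so there are at most $1+(d-1)t$ factors in all.
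\end{proof}

\section{Counting collisions}\label{sc:count}

From now on $f\in\F_p[x]$ has degree $d$, and $H>4\log d$. Choose a constant $\eta>0$ so small that, with
\[
n_1=\lfloor(1+\eta)H^{-1}\log p\rfloor,\qquad\eps=p^{-\eta},
\]
we have
\begin{equation}\label{range}
d^{2n_1}p^{-1/2}\leq\eps.
\end{equation}
We use the Lang--Weil estimate in the explicit form of Ghorpade and Lachaud.

\begin{theorem}[{\cite[Remark 11.3]{GL}}]\label{LW}
If a polynomial of degree $D$ in three variables over $\F_p$ is absolutely irreducible, then its number of zeros in $\F_p^3$ differs from $p^2$ by at most
\[
(D-1)(D-2)p^{3/2}+12(D+3)^4p.
\]
\end{theorem}

We also need a consequence of B\'ezout's inequality: two coprime polynomials of degree at most $D$ over $\overline{\F}_p$ have at most $D^2p$ common zeros in $\F_p^3$ (see \cite[Section 2.1]{CM}).

For $b,b'\in\F_p^n$ and given $(\gamma,\lambda)$, let $N(b,b')$ be the number of $x\in\F_p$ for which $x_n=x_n'$, in the notation of \eqref{orbit}.

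\begin{lemma}\label{collisions}
Let $n\leq n_1+1$ and $b\neq b'$. Let $s$ and $t$ be the lengths of the longest common prefix and suffix of $b$ and $b'$. Then
\[
\E N(b,b')\ll d^s(t+1).
\]
If $s=t=0$ and $n\geq3$, then $\E N(b,b')=1+O(\eps)$.
\end{lemma}

\begin{proof}
First let $s=0$. Then $p(p-1)\E N(b,b')$ counts the zeros of $F/\lambda$ with $\lambda\neq0$. This polynomial has degree at most $D=d^{n_1}$. It is not divisible by $\lambda$, so it has at most $Dp$ zeros with $\lambda=0$.

Consider its irreducible factors over $\overline{\F}_p$. A factor proportional to a polynomial over $\F_p$ has $p^2(1+O(\eps))$ zeros in $\F_p^3$, by Theorem \ref{LW} and \eqref{range}. Any other factor shares its zeros in $\F_p^3$ with a coprime Frobenius conjugate, so it has at most $D^2p\leq p^2$ of them. Both claims now follow from Proposition \ref{irred}.

If $s>0$, the common prefix replaces the starting point $x$ by $f(x_s)+\gamma$. This is a polynomial of degree $d^s$ in $x$, so it takes each value at most $d^s$ times. Thus $N(b,b')$ is at most $d^s$ times the corresponding count with the prefix deleted.
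\end{proof}

We now express these counts as inner products. Let $U$ and $T_a$ be the transition matrices of the maps $y\mapsto f(y)+\gamma$ and $y\mapsto y+\lambda a$. For a word $b$, and for a measure $\sigma$ on $\F_p^n$, put
\[
M_b=T_{b_1}UT_{b_2}\cdots UT_{b_n},\qquad M_\sigma=\sum_b\sigma(b)M_b.
\]
Then
\[
\langle M_b,M_{b'}\rangle=N(b,b'),\qquad P^n=UM_{\mu^{\otimes n}}.
\]
Let $J$ be the matrix with every entry $1/p$, and let $\Pi=I-J$. These are orthogonal projections, and they commute with each $T_a$. Since $UJ=J$, we have $\Pi U=\Pi U\Pi$. Since the fibres of $f$ have at most $d$ elements, $U$ has $l^2$ operator norm at most $\sqrt d$. Consequently, for any matrix $M$,
\begin{equation}\label{Ubound}
\|\Pi UM\|_2^2\leq d\|\Pi M\|_2^2,\qquad\|\Pi MU\|_2^2\leq d\|\Pi M\|_2^2.
\end{equation}

\begin{lemma}\label{orth}
\begin{enumerate}[label=(\roman*)]
\item If $3\leq n\leq n_1$, $b_1\neq b_1'$, and $b_n\neq b_n'$, then
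\[
\E\langle\Pi M_b,\Pi M_{b'}\rangle=O(\eps).
\]
\item The measure $\nu=uP^{n_1}$ satisfies $\E\,p\|\nu\|_2^2\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b^a$ be the word $b$ with its first letter changed to $a$. As $\lambda\neq0$, the matrix $J$ is the average of $T_a$ over $a\in\F_p$, so
\begin{equation}\label{Javg}
\langle JM_b,JM_{b'}\rangle=\langle JM_b,M_{b'}\rangle=\frac1p\sum_{a\in\F_p}N(b^a,b').
\end{equation}

In case (i), Lemma \ref{collisions} shows that $\E N(b^a,b')$ is $1+O(\eps)$ for $a\neq b_1'$, and $O(d^n)$ for $a=b_1'$. So \eqref{Javg} has mean $1+O(\eps)$. The same is true of $\langle M_b,M_{b'}\rangle$, and (i) follows by subtraction.

For (ii) take $n=n_1+1$. Every row of $JM_{\mu^{\otimes n}}$ equals $\nu$, so $p\|\nu\|_2^2$ is the average of \eqref{Javg} over independent $b,b'$ with law $\mu^{\otimes n}$. The term $a=b_1'$ contributes at most $1$. By Lemma \ref{collisions} the other terms together contribute $O(t+1)$ in mean, where $t$ is the length of the longest common suffix of $b$ and $b'$. Finally $\P(t\geq j)\leq\|\mu\|_2^{2j}$, and $\|\mu\|_2<1$.
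\end{proof}

\section{The peeling argument}\label{sc:peel}

In this section we find a large part of $P^n$ whose rows are nearly equal in $l^2$. For a nonnegative measure $\sigma$ on $\F_p^n$, put
\[
\mathcal E(\sigma)=\E\|\Pi M_\sigma\|_2^2.
\]
For words $h$ and $g$, possibly empty, define a measure on shorter words by $\sigma_{h,g}(b)=\sigma(hbg)$.

\begin{lemma}\label{peel}
If $3\leq n\leq n_1$, then
\[
\mathcal E(\sigma)\leq d\sum_{a\in\F_p}\mathcal E(\sigma_{a,\emptyset})+d\sum_{a\in\F_p}\mathcal E(\sigma_{\emptyset,a})+O(\eps\|\sigma\|^2).
\]
\end{lemma}

\begin{proof}
Expand $\mathcal E(\sigma)$ as a sum over pairs $b,b'$, and insert
\[
1=1_{b_1\neq b_1'}1_{b_n\neq b_n'}+1_{b_1=b_1'}+1_{b_n=b_n'}-1_{b_1=b_1'}1_{b_n=b_n'}.
\]
The first of the four resulting sums is $O(\eps\|\sigma\|^2)$, by Lemma \ref{orth}(i). The second and third equal
\[
\sum_a\E\|\Pi T_aUM_{\sigma_{a,\emptyset}}\|_2^2\quad\text{and}\quad\sum_a\E\|\Pi M_{\sigma_{\emptyset,a}}UT_a\|_2^2,
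\]
and we bound them by \eqref{Ubound}. The fourth is a sum of squared norms and is subtracted, so it may be dropped.
\end{proof}

Let $m_1=\lfloor\eta'\log p\rfloor$, where the constant $\eta'>0$ is so small that
\begin{equation}\label{m1}
d^{4m_1}\leq p^{\eta/2},\qquad\min_{a\in\supp\mu}\mu(a)^{m_1+1}>1/p.
\end{equation}

\begin{proposition}\label{prune}
Let $1\leq m\leq m_1$ and $1\leq n\leq n_1$. There is a matrix $B$, depending on $(\gamma,\lambda)$, such that
\begin{enumerate}
\item $0\leq B\leq P^n$ entrywise,
\item every row of $B$ has sum $1-q$, where $q$ does not depend on $(\gamma,\lambda)$ and
\[
q\leq\P(I_n<\log p+4m\log d)+O(e^{-cm}),
\]
\item $\E\|\Pi B\|_2^2\ll4^{-m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a word of length $n$ \emph{regular} if, whenever it is written as $hbg$ with $|h|+|g|\geq m$, we have
\[
\mu(h)\mu(g)\leq d^{-4(|h|+|g|)}.
\]
Since $H>4\log d$, Hoeffding's inequality bounds the $\mu^{\otimes n}$-measure of the irregular words by
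\[
\sum_{j\geq m}(j+1)\P(I_j<4j\log d)\ll e^{-cm}.
\]
Let $\sigma$ be the restriction of $\mu^{\otimes n}$ to the regular words of mass at most $d^{-4m}/p$, and let $B=UM_\sigma$. Then (1) and (2) hold. For (3), by \eqref{Ubound} it suffices to show that $\mathcal E(\sigma)\ll4^{-m}$. We may assume $n\geq m+2$, since otherwise $\sigma=0$ by \eqref{m1}.

Put
\[
\mathcal E_{s,t}=\sum_{|h|=s,\ |g|=t}\mathcal E(\sigma_{h,g}).
\]
The corresponding sum of $\|\sigma_{h,g}\|^2$ is at most $1$. So for $s+t<m$, Lemma \ref{peel} gives
\[
\mathcal E_{s,t}\leq d\mathcal E_{s+1,t}+d\mathcal E_{s,t+1}+O(\eps).
\]
Iterating,
\begin{equation}\label{iterate}
\mathcal E(\sigma)\leq(2d)^m\Big(\max_{s+t=m}\mathcal E_{s,t}+O(\eps)\Big).
\end{equation}

Let $s+t=m$. Dropping the projection $\Pi$, we have
\[
\mathcal E_{s,t}\leq\sum_{|h|=s,\ |g|=t}\ \sum_{b,b'}\sigma(hbg)\,\sigma(hb'g)\,\E N(b,b').
\]
The terms with $b=b'$ contribute $p\|\sigma\|_2^2\leq d^{-4m}$. Group the other terms by the lengths $i$ and $j$ of the longest common prefix and suffix of $b$ and $b'$. Once $hbg$ is given, $hb'g$ must agree with it in the first $s+i$ and the last $t+j$ places. These two sets of places are disjoint, because $b\neq b'$. By regularity of $hbg$, the words $hb'g$ with this property have total mass at most $d^{-4(m+i+j)}$. Lemma \ref{collisions} now gives
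\[
\mathcal E_{s,t}\ll d^{-4m}+\sum_{i,j\geq0}d^i(j+1)d^{-4(m+i+j)}\ll d^{-4m}.
\]
Also $\eps\leq d^{-4m}$, by \eqref{m1}. So \eqref{iterate} yields $\mathcal E(\sigma)\ll(2d^{-3})^m\leq4^{-m}$.
\end{proof}

\section{The upper and lower bounds}\label{sc:bounds}

We first prove Theorem \ref{everyf}(i), together with the estimate
\begin{equation}\label{pinu}
\E\|\pi-\nu\|\ll p^{-\delta}
\end{equation}
for some constant $\delta>0$. Recall that $\nu=uP^{n_1}$.

Let $B_1$ and $q_1$ be given by Proposition \ref{prune} with $n=n_1$ and $m=m_1$. By \eqref{m1} and Hoeffding's inequality, for small enough $\delta$ we have
\[
q_1\ll p^{-\delta},\qquad\E\|\Pi B_1\|_2^2\ll p^{-5\delta}.
\]
By Markov's inequality and Lemma \ref{orth}(ii), all but a proportion $O(p^{-\delta})$ of the pairs $(\gamma,\lambda)$ satisfy
\[
\|\Pi B_1\|_2\leq p^{-2\delta},\qquad p^{1/2}\|\nu\|_2\leq p^\delta.
\]
Fix such a pair.

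If the entries of a row vector $v$ sum to zero, then $vB_1=v\Pi B_1$, and the entries of $vB_1$ again sum to zero. Hence $\|vB_1^r\|_2\leq p^{-2\delta r}\|v\|_2$ for all $r\geq1$. The matrix $P^{rn_1}-B_1^r$ is nonnegative, with row sums at most $rq_1$. Therefore
\begin{equation}\label{contract}
\|vP^{rn_1}\|\leq rq_1\|v\|+p^{1/2-2\delta r}\|v\|_2.
\end{equation}
For $r_0=\lceil1/\delta\rceil$ this gives $\|vP^{r_0n_1}\|\ll p^{-\delta}\|v\|$. Taking $v$ to be the difference of two stationary measures proves uniqueness. Taking $v=\delta_y-\pi$ proves the rest of part (i).

Now apply \eqref{contract} with $r=1$ and $v=\nu-u$. Since $\|\nu-u\|_2\leq\|\nu\|_2$, we get $\|\nu P^{n_1}-\nu\|\ll p^{-\delta}$. As $P$ does not increase $l^1$ norms, telescoping gives $\|\nu P^{r_0n_1}-\nu\|\ll p^{-\delta}$. But $\nu P^{r_0n_1}$ is within $O(p^{-\delta})$ of $\pi$. This proves \eqref{pinu}.

\begin{proof}[Proof of Theorem \ref{everyf}(ii)]
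For the lower bound, let $\mathcal X$ be the set of values of $X_n$ arising from words $b$ with $\mu(b)\geq e^T/p$. Then $|\mathcal X|\leq pe^{-T}$, so by Cauchy--Schwarz
\begin{align*}
\Delta_n&\geq(\delta_xP^n)(\mathcal X)-\pi(\mathcal X)\\
&\geq\P(I_n\leq\log p-T)-e^{-T/2}p^{1/2}\|\nu\|_2-\|\pi-\nu\|.
\end{align*}
The last two terms have mean $O(e^{-T/2}+p^{-\delta})$, by Lemma \ref{orth}(ii) and \eqref{pinu}.

For the upper bound, first let $n\leq n_1$ and $1\leq m\leq m_1$, and take $B$ and $q$ from Proposition \ref{prune}. Then
\begin{align*}
2\Delta_n=\|(\delta_x-\pi)P^n\|
&\leq2q+\|\pi-\nu\|+\|(\delta_x-\nu)\Pi B\|\\
&\leq2q+\|\pi-\nu\|+p^{1/2}\|\delta_x\Pi B\|_2+p^{1/2}\|\nu\|_2\|\Pi B\|_2.
\end{align*}
The average of $p\|\delta_x\Pi B\|_2^2$ over $x$ is $\|\Pi B\|_2^2$. So by Cauchy--Schwarz the last three terms have mean $O(p^{-\delta}+2^{-m})$.

The required bound follows on taking
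\[
m=\min\big(m_1,\lfloor T/(4\log d)\rfloor\big).
\]
(If this is zero, then $T$ is bounded and there is nothing to prove.) The choice $n=n_1$, $m=m_1$ gives $\E\Delta_{n_1}\ll p^{-c}$. This covers all $n>n_1$, since $\Delta_n$ is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $X_n$ follows \eqref{family}, then $(X_n-x)/\lambda$ follows \eqref{chain} with the polynomial
\[
\tilde f(y)=\lambda^{-1}\big(f(x+\lambda y)+\gamma-x\big).
\]
For fixed $x,\gamma,\lambda$, the map $f\mapsto\tilde f$ permutes the polynomials of degree $d$. Averaging Theorem \ref{everyf} over $f$, we find that its conclusions hold for \eqref{chain} with a uniformly random polynomial, where now $\Delta_n=\frac12\|\mu_n-\pi\|$.

If $V=0$ then $I_n=Hn$. Apply Theorem \ref{everyf}(ii) at the last $n$ with $Hn\leq\log p-T$ and at the first $n$ with $Hn\geq\log p+T$. Markov's inequality and monotonicity of $\Delta_n$ give part (ii).

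If $V>0$, apply it with $(\log p)^{1/4}$ in place of $T$, and with
\[
n=\lfloor H^{-1}\log p+r\sqrt{\log p}\rfloor
\]
for fixed real $r$. By the central limit theorem, $\Delta_n$ tends in probability to $\Phi(-rH^{3/2}V^{-1/2})$. This is also the limit of $\Phi((\log p-Hn)/\sqrt{Vn})$. Both quantities are nonincreasing in $n$, and the limit decreases continuously from $1$ to $0$ as $r$ increases. Approximating by finitely many values of $r$, we conclude that the supremum over $n$ of their absolute difference tends to zero in probability. This proves part (i).
\end{proof}

\section{The stationary measure in the quadratic case}\label{sc:stationary}

We now prove Theorem \ref{stationary}. After completing the square and rescaling, the chain \eqref{chain} with a uniformly random quadratic polynomial becomes the chain that applies the maps
\[
g_a(x)=x^2+\gamma+\lambda a
\]
with probabilities $\mu(a)$, where $(\gamma,\lambda)$ is uniform in $\F_p\times\F_p^\times$. For a word $w$ of length $j$, put
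\[
g_w=g_{w_j}\circ\cdots\circ g_{w_1},\qquad v_w=g_w(0).
\]
By the chain rule, the critical values of $g_w$ are the $v_{w'}$, with $w'$ a nonempty suffix of $w$.

Distinct nonempty words give distinct polynomials $v_w\in\F_p[\gamma,\lambda]$. Indeed $v_w$ has degree $2^{j-1}$ and is monic of that degree in $\gamma$, so it determines $j$. The claim is clear for $j=1$. If $v_{wa}=v_{w'a'}$ with $|w|=|w'|\geq1$, then
\[
(v_w-v_{w'})(v_w+v_{w'})=\lambda(a'-a).
\]
The second factor has positive degree in $\gamma$. So $v_w=v_{w'}$ and $a=a'$, and the claim follows by induction. In particular, for two distinct nonempty words of length at most $j+1$, the equation $v_w=v_{w'}$ holds for only a proportion $O(2^j/p)$ of the parameters.

Let
\[
h_j(y)=p\,(uP^j)(y)=\sum_{|w|=j}\mu(w)\,|\{x\in\F_p:g_w(x)=y\}|.
\]
The next lemma says that $\pi(y)$ is nearly determined by the preimages of $y$ of bounded depth.

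\begin{lemma}\label{local}
For $1\leq m\leq n_1$ we have $\E\|\pi-uP^m\|\ll\|\mu\|_2^m+p^{-c}$.
\end{lemma}

\begin{proof}
Let $\chi$ be the quadratic character, and let $1\leq j<n_1$. Then
\[
h_{j+1}(y)-h_j(y)=\sum_a\sum_{|w|=j}\mu(aw)\sum_{g_w(x)=y}\chi(x-v_a).
\]
Squaring and summing over $y$, we obtain the average, with weights $\mu(aw)\mu(a'w')$, of
\begin{equation}\label{charsum}
\sum_{(x,x')\in Z(\F_p)}\chi\big((x-v_a)(x'-v_{a'})\big),
\end{equation}
where $Z$ is the curve $g_w(x)=g_{w'}(x')$. Trivially \eqref{charsum} is at most $2^jp$.

Fix $aw$ and $a'w'$. Outside a proportion $O(j2^j/p)$ of the parameters, $v_{aw}$ is not a critical value of $g_{w'}$, and it differs from $v_{a'w'}$ unless $aw=a'w'$. Assume this. Then the line $x=v_a$ meets $Z$ transversally at smooth points. It meets every component, since the equation of $Z$ is monic in $x'$. At such a point, $x'=v_{a'}$ is possible only if $aw=a'w'$ and the point lies on the component $x=x'$. So, with this one exception, $(x-v_a)(x'-v_{a'})$ has a simple zero on every component of $Z$.

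Consider an absolutely irreducible component of degree $e$ other than the exceptional one. If it is defined over $\F_p$, it contributes $O(e^2p^{1/2})$ to \eqref{charsum}. This follows from Weil's bound for its normalization and for the double cover defined by the square root of our function, both of which are absolutely irreducible of genus $O(e^2)$. If it is not defined over $\F_p$, it has $O(e^2)$ rational points. The degrees $e$ add up to at most $2^j$, and the exceptional component contributes at most $p$. Hence, by \eqref{range},
\[
\E\,\frac1p\sum_y\big(h_{j+1}(y)-h_j(y)\big)^2\leq\|\mu\|_2^{2j+2}+O(\eps).
\]
By Cauchy--Schwarz, $\E\|uP^{j+1}-uP^j\|\ll\|\mu\|_2^j+\eps^{1/2}$. Now sum over $m\leq j<n_1$ and use \eqref{pinu}.
\end{proof}

At bounded depth we use the ramification argument that is standard for Galois groups of iterates, going back to Odoni \cite{Odo}.

\begin{lemma}\label{tree}
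Fix $m$, and suppose that the values $v_w$ are distinct as $w$ ranges over the nonempty words of length at most $m$ with letters in $\supp\mu$. Then, for uniform $y\in\F_p$, the distribution of $h_m(y)$ is within $O_m(p^{-1/2})$ of that of $W_m$ in total variation.
\end{lemma}

\begin{proof}
Treat $y$ as an indeterminate. The pairs $(w,x)$ with $|w|\leq m$ and $g_w(x)=y$ form a labelled tree. The children of $(w,x)$ with label $a$ are $(aw,\pm\sqrt{x-v_a})$. Let $K_j$ be the field generated over $\overline{\F}_p(y)$ by the vertices of depth at most $j$.

Let $(w,x)$ have depth $j<m$, and let $a\in\supp\mu$. By hypothesis $K_j$ is unramified above $y=v_{aw}$. Since $g_w(X)-y$ is irreducible, there is a place of $K_j$ above this point at which $x$ takes the value $v_a$. There $x-v_a$ has a simple zero. Every other radicand $x'-v_{a'}$ at depth $j$ is a unit there. For a different word $a'w'$ this is because $v_{a'w'}\neq v_{aw}$. For the same word it is because $v_a$ is a simple root of $g_w(X)-v_{aw}$.

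So the radicands at each depth are independent modulo squares, and the Galois group of $K_m$ is the full automorphism group of the labelled tree. The Galois group over $\F_p(y)$ cannot be larger, so it is the same. The degree and genus of $K_m$ are $O_m(1)$. By Chebotarev's theorem for function fields, the Frobenius class of a uniform $y\in\F_p$ is therefore distributed like the class of a uniform automorphism, up to an error $O_m(p^{-1/2})$.

Away from the $O_m(1)$ branch points, the preimages of $y$ in $\F_p$ are the vertices fixed by Frobenius. The fixed vertices of a uniform automorphism form exactly the random tree that defines $W_m$.
\end{proof}

For fixed $m$, the hypothesis of Lemma \ref{tree} holds for a proportion $1-o(1)$ of the parameters. Combining the two lemmas, and letting first $p$ and then $m$ tend to infinity, gives the first assertion of Theorem \ref{stationary}.

The increment $W_{j+1}-W_j$ has variance $\|\mu\|_2^{2j+2}$. So the martingale is bounded in $L^2$, and $W$ has mean $1$. Thus $\P(W=0)<1$. Conditioning on the first generation shows that $\P(W=0)$ is a fixed point of the strictly convex function
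\[
s\mapsto((1+s^2)/2)^{|\supp\mu|},
\]
so $\P(W=0)=\alpha$. The first assertion now implies $|\supp\pi|\geq(1-\alpha-o(1))p$.

Conversely, $\pi=\pi P^m$ vanishes wherever $h_m$ does. The probability $\P(W_m=0)$ is the $m$th iterate of the same function at $0$, so it tends to $\alpha$. Lemma \ref{tree} then gives $|\supp\pi|\leq(1-\alpha+o(1))p$, and Theorem \ref{stationary} is proved.

\section{Open problems}\label{sc:OP}

Proposition \ref{irred} makes no assumption about the size of the alphabet. The main obstacle at small entropy is the point count. For quadratic $f$ and two equally likely steps, the collision surface has degree about $p$ at the entropic time, and Theorem \ref{LW} then says nothing.

\begin{OP}
Does Theorem \ref{main} hold whenever $H>0$?
\end{OP}

From the worst starting point, Theorem \ref{everyf} determines the mixing time only up to a constant factor.

\begin{OP}
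For almost all $(\gamma,\lambda)$, is there cutoff at time $H^{-1}\log p$ from every starting point simultaneously?
\end{OP}

Finally, the average over parameters is essential to our argument.

\begin{OP}
Let $f(x)=x^2+1$ and let $\mu$ be uniform on $\{-8,\dots,8\}$. Does the chain \eqref{chain} mix in $O(\log p)$ steps for all large primes $p$, or for almost all of them?
\end{OP}

\begin{thebibliography}{BCS19}

\bibitem[Bac91]{Bach} E. Bach, \emph{Toward a theory of Pollard's rho method}, Inform. and Comput. \textbf{90} (1991), 139--155.

\bibitem[BCS18]{BCS1} C. Bordenave, P. Caputo, and J. Salez, \emph{Random walk on sparse random digraphs}, Probab. Theory Related Fields \textbf{170} (2018), 933--960.

\bibitem[BCS19]{BCS2} C. Bordenave, P. Caputo, and J. Salez, \emph{Cutoff at the ``entropic time'' for sparse Markov chains}, Probab. Theory Related Fields \textbf{173} (2019), 261--292.

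\bibitem[BV22]{BV} E. Breuillard and P. P. Varj\'u, \emph{Cut-off phenomenon for the $ax+b$ Markov chain over a finite field}, Probab. Theory Related Fields \textbf{184} (2022). arXiv:1909.09053.

\bibitem[CM06]{CM} A. Cafure and G. Matera, \emph{Improved explicit estimates on the number of solutions of equations over a finite field}, Finite Fields Appl. \textbf{12} (2006), 155--185.

\bibitem[CD20]{CD} S. Chatterjee and P. Diaconis, \emph{Speeding up Markov chains with deterministic jumps}, Probab. Theory Related Fields \textbf{178} (2020). arXiv:2004.11491.

\bibitem[CDG87]{CDG} F. R. K. Chung, P. Diaconis, and R. L. Graham, \emph{Random walks arising in random number generation}, Ann. Probab. \textbf{15} (1987), 1148--1165.

\bibitem[DHI21]{DHI} P. Diaconis, J. He, and I. M. Isaacs, \emph{The square-and-add Markov chain}, Math. Intelligencer \textbf{43} (2021). arXiv:2008.11253.

\bibitem[EV21]{EV} S. Eberhard and P. P. Varj\'u, \emph{Mixing time of the Chung--Diaconis--Graham random process}, Probab. Theory Related Fields \textbf{179} (2021), 317--344.

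\bibitem[GL02]{GL} S. R. Ghorpade and G. Lachaud, \emph{\'Etale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields}, Mosc. Math. J. \textbf{2} (2002), 589--631.

\bibitem[He22]{He} J. He, \emph{Markov chains on finite fields with deterministic jumps}, Electron. J. Probab. \textbf{27} (2022). arXiv:2010.10668.

\bibitem[HPX22]{HPX} J. He, H. T. Pham, and M. W. Xu, \emph{Mixing time of fractional random walk on finite fields}, Electron. J. Probab. \textbf{27} (2022). arXiv:2102.02781.

\bibitem[HB17]{HB} D. R. Heath-Brown, \emph{Iteration of quadratic polynomials over finite fields}, Mathematika \textbf{63} (2017), 1041--1059.

\bibitem[Odo85]{Odo} R. W. K. Odoni, \emph{The Galois theory of iterates and composites of polynomials}, Proc. London Math. Soc. (3) \textbf{51} (1985), 385--414.

\bibitem[Shk21]{Shk} I. D. Shkredov, \emph{On multiplicative Chung--Diaconis--Graham process} (2021). arXiv:2106.09615.

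\end{thebibliography}

\end{document}
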